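# Non-smoothable 2-knots in the 4-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct infinitely many locally flat 2-spheres in $S^4$ that are not topologically isotopic to smooth ones. We also show that a locally flat 2-knot with the group of the 2-twist-spun trefoil is smoothable only if it is topologically equivalent to that knot. The examples come from the Kim–Ruberman analysis of knot surgery. The obstruction is a bound on $\rho$-invariants, proved using instantons on an infinite cyclic cover.

## 1. Introduction

Two locally flat surfaces in $S^4$ are *equivalent* if a homeomorphism of $S^4$ carries one to the other. A surface is *smoothable* if it is equivalent to a smooth one. Problem 4.32 of the K3 list [K3] asks whether $S^4$ contains non-smoothable surfaces.

**Previous results.** Conway and Galvin [CG] constructed non-orientable examples of every non-orientable genus $h\ge 9$. They apply Donaldson's theorem to the double branched cover. For an orientable surface that cover has signature zero, and for a sphere it has $b_2=0$, so their obstruction vanishes. To my knowledge, no orientable example of any genus was known.

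Surgery theory gives infinitely many topological manifolds homotopy equivalent to $S^1\times L(p,q)$ (Kwasik–Schultz [KS]; see also [KPR]). It applies similarly to 2-knots with finite commutator subgroup (Hillman [H]). It does not decide which of these objects are smoothable. Taniguchi [Tan] restricts which homology spheres can be smooth Seifert hypersurfaces of a smooth 2-knot. To obstruct smoothability, one must allow arbitrary Seifert hypersurfaces.

**New results.** Throughout, $p\geq3$ is odd and $G=\mathbb Z/p$. Put
$$\pi_\pm=\langle a,t\mid a^p=1,\ tat^{-1}=a^{\pm1}\rangle .$$

**Theorem A.** *For each odd $p\ge3$ there are infinitely many inequivalent locally flat 2-spheres in $S^4$ with knot group $\pi_-$ whose compact exteriors admit no smooth structure. None of them is a smooth submanifold for any smooth structure on $S^4$.*

For $p=3$ we obtain a complete answer.

**Theorem B.** *Let $p=3$.*

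1. *For each sign, the closed orientable topological 4-manifolds with fundamental group $\pi_\pm$ and Euler characteristic zero form a sequence $X^n_\pm$, $n\in\mathbb Z$, of distinct homeomorphism types. Only $X^0_\pm$ is smoothable. In particular, every closed smooth 4-manifold homotopy equivalent to $S^1\times L(3,1)$ is homeomorphic to it.*
2. *A locally flat 2-knot with group $\pi_-$ is smoothable if and only if it is equivalent to the 2-twist-spun trefoil.*

Both theorems rest on the following bound for the topological invariants $\rho_\chi$ defined in §2. These are indexed by characters $\chi:G\to U(1)$.

**Theorem C.** *Let $X$ be a closed oriented smooth 4-manifold with an infinite cyclic cover homotopy equivalent to $L(p,q)$. Then*
$$\min_{\chi\ne1}\rho_\chi(X)\le 6-\frac8p,\qquad \max_{\chi\ne1}\rho_\chi(X)\ge -6+\frac8p .$$

**Method.** Kim and Ruberman [KR] study Fintushel–Stern knot surgery through the degree-one map from a knot exterior to the unknot exterior. They compute the normal invariant of the resulting map of 4-manifolds and then examine an obstruction in $L_5$. For their finite cyclic groups, this obstruction vanishes. We carry out the same steps for $\pi_\pm$. Here the obstruction records the Tristram–Levine signatures of the knot, and so it produces new topological manifolds.

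Theorem C uses Donaldson's cobordism argument [D1] in Taubes's end-periodic setting [T]. The use of fractional charge to control compactness goes back to Fintushel–Stern [FS] and Furuta [Fu]. We show that if the bound fails, the charge-one moduli space gives a null-bordism of the lens space over $BG$, which is impossible.

We use topological transversality, normal bundles, and the $s$-cobordism theorem for virtually cyclic groups from [FQ].

## 2. The $\rho$-invariants

Write $\mathbb C_\chi$ for the local system defined by $\chi$, and $\sigma_\chi$ for the signature with these coefficients. Let $Y$ be a closed oriented 3-manifold over $BG$. Some multiple $mY$ bounds a 4-manifold $V$ over $BG$. Set
$$\rho_\chi(Y)=\tfrac1m\big(\sigma_\chi(V)-\sigma(V)\big).$$
This is independent of $V$, which may be topological [W, §14B]. We have $\rho_{\bar\chi}=\rho_\chi$, and $\rho_\chi(L(3,1))=\pm\frac13$ for $\chi\neq1$ [APS].

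Let $X$ be a closed oriented topological 4-manifold with an epimorphism $\pi_1X\to G\rtimes\mathbb Z$ whose associated cover has the homology of $S^3$. Let $Z$ be the infinite cyclic cover, with ends $\pm\infty$. A *cross-section* is a closed locally flat hypersurface $Y$ dividing $Z$ into neighbourhoods of the two ends. We orient it as the boundary of the negative side, and define
$$\rho_\chi(X)=\rho_\chi(Y).$$
Interchanging the ends changes the sign.

**Lemma 2.1.** *The number $\rho_\chi(X)$ is independent of $Y$. It is invariant under topological $\mathbb Z[G\rtimes\mathbb Z]$-homology cobordism.*

*Proof.* Let $W$ be such a cobordism, possibly a product, and choose cross-sections $Y,Y'$ for its two boundary components. By transversality, the infinite cyclic cover of $W$ splits as $W_-\cup_VW_+$, where $V$ is a compact cobordism from $Y$ to $Y'$.

This cover has $H_2(\,\cdot\,;\mathbb C_\chi)=0$. Hence, with these coefficients, $H_2(V)\to H_2(W_-)\oplus H_2(W_+)$ is onto. So $H_2(V)$ is the sum of the kernels of the maps to $H_2(W_-)$ and $H_2(W_+)$. Both kernels are isotropic for the intersection form. Thus $\sigma_\chi(V)=0$ for every $\chi$, including $\chi=1$. ∎

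## 3. Knot surgery, and the proofs of Theorems A and B

In this section we assume Theorem C.

### 3.1. Construction

Let $L=L(p,q)=S^3/G$, and let $\iota$ be the involution induced by $(z,w)\mapsto(\bar z,\bar w)$. Put $X_+=S^1\times L$, and let $X_-$ be the mapping torus of $\iota$. Then $\pi_1X_\pm=\pi_\pm$.

The circle $\gamma=\{w=0\}$ generates $\pi_1L$. It has an invariant solid torus neighbourhood $U$, on whose boundary $\iota$ acts by $-1$. Regard $U$ as the exterior of the unknot, with meridian parallel to $\gamma$.

Let $J\subset S^3$ be an invertible knot whose $p$-fold branched cover is a homology sphere. Replace $U$ by the exterior $E(J)$, matching meridians and longitudes, to obtain $L_J$. Since $J$ is invertible, $\iota|_{L\setminus U}$ extends to a diffeomorphism $\iota_J$ of $L_J$. Let $X_+(J)=S^1\times L_J$, and let $X_-(J)$ be the mapping torus of $\iota_J$. These manifolds are obtained by knot surgery along a torus and a Klein bottle, respectively.

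As in [KR], there is a degree-one map $g:E(J)\to U$ extending the boundary identification. It is unique up to homotopy rel boundary, since $U\simeq S^1$ and $H^1(E(J),\partial)=0$. Hence $g\iota_J\simeq\iota g$ rel boundary, and we obtain fibre-preserving degree-one maps
$$f_J:X_\pm(J)\to X_\pm .$$
The $p$-fold cyclic cover of $E(J)$ is a homology circle. By Mayer–Vietoris, $L_J\to L$ is a $\mathbb ZG$-homology equivalence. Therefore $f_J$ is a $\mathbb Z\pi_\pm$-homology equivalence, and it is onto on $\pi_1$ with perfect kernel.

For a suitable sign convention for the Tristram–Levine signature $\sigma_J$, we have
$$\rho_\chi(L_J)=\rho_\chi(L)+\sigma_J(\chi(\gamma)).\tag{1}$$
To see this, glue $L\times I$ to $S^3_0(J)\times I$ by identifying $U$ with the surgery solid torus. The result is a cobordism over $BG$ from $L\sqcup S^3_0(J)$ to $L_J$. Its second homology with coefficients in any $\mathbb C_\chi$ comes from the boundary, so its signatures vanish. Finally, $\rho_\chi(S^3_0(J))=\sigma_J(\chi(\gamma))$ by [CaG].

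We now apply the topological plus construction [FQ, §11.1]. Given a compact 4-manifold and an epimorphism with perfect kernel from its fundamental group to a polycyclic group $\pi$, it provides a $\mathbb Z\pi$-homology cobordism in which both the cobordism and the new boundary component have fundamental group $\pi$. By obstruction theory, $f_J$ extends over this cobordism. By Whitehead's theorem, the extension is a homotopy equivalence on the new boundary component.

Let $J_n$ be the connected sum of $n$ copies of the torus knot $T(2,p+2)$, using mirror images if $n<0$. These knots are invertible. They satisfy our homological hypothesis because $\Sigma(2,p,p+2)$ is a homology sphere. Define $X^n_\pm\simeq X_\pm$ to be the result of the plus construction on $X_\pm(J_n)$, with $X^0_\pm=X_\pm$.

The signature of $T(2,r)$ at $e^{i\vartheta}$ is nonzero and of constant sign for $\pi/r<\vartheta\le\pi$. So (1) and Lemma 2.1 give
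$$\rho_\chi(X^n_\pm)=\rho_\chi(L)+ns_\chi\qquad(\chi\ne1),\tag{2}$$
where the integers $s_\chi$ are nonzero and all have the same sign. For $p=3$ the knot is $T(2,5)$, and $|s_\chi|=4$.

### 3.2. Proof of Theorem A

By (2) and Theorem C, $X^n_-$ is not smoothable for large $|n|$. The homeomorphism invariant $\max_\chi|\rho_\chi|$ is unbounded on this family.

The element $t$ normally generates $\pi_-$, because $p$ is odd. Surgery on a loop representing $t$ in $X^n_-$ gives a simply connected manifold with Euler characteristic two. By Freedman's theorem this manifold is $S^4$. The belt sphere $K_n$ is a locally flat 2-knot with group $\pi_-$.

Every homeomorphism of $S^1\times S^2$ extends over $S^1\times D^3$, so the exterior of $K_n$ determines $X^n_-$. Moreover, a smooth structure on the exterior would give one on $X^n_-$. ∎

### 3.3. Proof of Theorem B

By (2), for $\chi\ne1$ the values $|\rho_\chi(X^n_\pm)|$ are the numbers $|\frac13+4n|$, up to replacing $n$ by $-n$. They are distinct, and they are at least $\frac{11}3$ for $n\neq0$. For smooth manifolds, Theorem C gives $|\rho_\chi|\le\frac{10}3$. To prove part 1, it remains to show that the list is complete.

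Let $X$ be closed and orientable, with fundamental group $\pi=\pi_\pm$ and Euler characteristic zero. Since $\pi$ has two ends, the universal cover is homotopy equivalent to $S^3$ [H, Theorem 11.1]. So the infinite cyclic cover is homotopy equivalent to $L=L(3,1)$. The deck transformation preserves the class of a cross-section, and hence has degree one. Self-maps of $L$ are determined up to homotopy by their degree and their action on $\pi_1$ [O]. Thus there is a homotopy equivalence $f:X\to X_\pm$.

We use two standard computations for $G=\mathbb Z/3$.

* The groups $\mathrm{Wh}(G)$ and $\widetilde K_0(\mathbb ZG)$ vanish. So do the twisted Nil groups, by Mayer–Vietoris for the square with corners $\mathbb ZG,\ \mathbb Z,\ \mathbb Z[e^{2\pi i/3}],\ \mathbb F_3$. Hence $\mathrm{Wh}(\pi)=0$ [FH].
* We have $L_5(\mathbb ZG)=0$, and $L_4(\mathbb ZG)$ is detected by signatures [B; W, §13A]. Therefore the splitting map $L_5(\mathbb Z\pi)\to L_4(\mathbb ZG)$ in the Wang sequence [R] is injective.

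For an element of $L_4(\mathbb ZG)$, both $\sigma$ and $\sigma+2\sigma_\chi$ are signatures of even unimodular integral forms. We therefore have an injection
$$(\sigma,\ \sigma_\chi-\sigma):L_5(\mathbb Z\pi)\hookrightarrow 8\mathbb Z\oplus4\mathbb Z .$$

Since $H^2(X_\pm;\mathbb Z/2)=0$, normal invariants of $X_\pm$ are detected by the signature. Hence there are normal bordisms $W$ and $W_n$ from the identity to $f$ and to $f_{J_n}$.

The transverse preimage of $L\times I$ in $W_n$ is a cobordism from $L$ to $L_{J_n}$. Its surgery obstruction is the image of that of $W_n$ under the splitting map. By (1), the second coordinate is $ns_\chi$. The first coordinate can be changed by any multiple of $8$, by adding a normal invariant of $X_\pm\times I$ rel boundary.

We can therefore choose $n$ and $W_n$ so that $W_n$ and $W$ have the same obstruction. Glue these two bordisms together and attach the plus cobordism. This gives a normal bordism from $X$ to $X^n_\pm$ with zero obstruction. Surgery turns it into an $s$-cobordism, so $X\cong X^n_\pm$. This proves part 1.

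Now let $K$ be a smooth 2-knot with group $\pi_-$. By part 1, surgery on $K$ gives a manifold homeomorphic to $X_-$. We recover $K$ by surgery on a framed loop representing some $a^kt^{\pm1}$, and this element is conjugate to $t^{\pm1}$. Homotopic embedded loops in a 4-manifold are isotopic. So we may take the loop to be the section through the fixed point $[1,0]$ of $\iota$.

The map $(z,w)\mapsto(z,-w)$ commutes with $\iota$ and fixes $[1,0]$. At that point, the two derivatives are half-turns about perpendicular axes, so their lifts to $\mathrm{Spin}(3)$ anticommute. The induced diffeomorphism of $X_-$ therefore exchanges the two framings of the section. Hence $K$ is unique up to equivalence. The 2-twist-spun trefoil is a smooth knot with this group [Z], which proves part 2. ∎

## 4. Instantons on the infinite cyclic cover

From now on, $X$ is as in Theorem C, and $Z\simeq L(p,q)$ is its infinite cyclic cover.

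Choose a smooth map $\tau:Z\to\mathbb R$ with $\tau(tz)=\tau(z)+1$ for which $Y=\tau^{-1}(0)$ is a connected regular level. Write $Z[m,n]=\tau^{-1}[m,n]$ and $Z_j=Z[j,j+1]$.

Replacing $X$ by a finite cyclic cover changes neither $Z$ nor $\rho_\chi$. So we may assume that $t$ acts trivially on $G$ and that $\pi_1Z_j\to G$ is onto. Each $\mathbb C_\chi$ then descends to $X$. Let $B_\chi$ be the flat $SU(2)$ connection with holonomy $\chi\oplus\chi^{-1}$, and write $\theta$ for the trivial connection.

Choose a metric that is periodic outside the interior of $Z_0$ and Euclidean on a ball of radius $2$ about a point $x_0\in Z_0$. We will perturb it slightly in a second, disjoint ball in $Z_0$. The constants below can be taken uniform under such perturbations.

We use the following standard facts about anti-self-dual (ASD) $SU(2)$ connections [DK].

* On a ball with small energy, there is a gauge in which all interior derivatives of the connection form are bounded by multiples of $\|F\|_{L^2}$.
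* A sequence with bounded energy has a subsequence that converges locally, modulo gauge, away from finitely many points. Each such point absorbs energy at least $8\pi^2$.
* The solutions of energy $8\pi^2$ on $\mathbb R^4$ are the standard instantons, parametrized by centre and scale. They are irreducible and unobstructed.

### 4.1. Small energy

**Lemma 4.1.** *There are $R,\epsilon_0,\delta_0,C>0$ with the following property. Let $A$ be ASD on $Z[m-R,n+R]$, where $m$ and $n$ may be infinite, and suppose $\eta=\|F_A\|_{L^2}<\epsilon_0$. Then $A|_{Z[m,n]}$ is isomorphic to $B_\chi+a$ for some $\chi$, with*
$$\|a\|_{C^4(Z_j)}\le C\eta\,e^{-\delta_0\min(j-m,\;n-j)}.$$

*Proof.* Let $\eta_j$ be the $L^2$ norm of $F_A$ on a neighbourhood of $Z[j,j+2]$ of large fixed size. Cover $Z[j,j+2]$ by a finite good cover of balls, chosen periodically in $j$. In small-energy gauges, the connection forms are $O(\eta_j)$ and the transition functions are within $O(\eta_j)$ of constants, in $C^5$. Normalize these constants to be $1$ along a maximal tree of the nerve.

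Each remaining constant is, up to $O(\eta_j)$, the holonomy of a fixed loop. That loop is homotopic in $Z$ to a power of a fixed loop $\gamma$ generating $G$, and $\gamma^p$ is null-homotopic. We choose the neighbourhood above to contain these finitely many homotopies. Along a homotopy, holonomy changes by at most a constant times its area times $\sup|F_A|$.

It follows that the holonomy of $\gamma$ is within $O(\eta_j)$ of an element of order dividing $p$. The transition functions are then within $O(\eta_j)$ of those of some $B_\chi$. Correcting the difference with a partition of unity gives $A\cong B_\chi+O(\eta_j)$ on $Z[j,j+2]$.

Two consecutive identifications differ on $Z_{j+1}$ by an almost parallel bundle isomorphism. By the Poincaré inequality, it is within $O(\eta_j+\eta_{j+1})$ of a parallel isomorphism. The latter extends over $Z$, because $\pi_1Z_{j+1}\to G$ is onto. We can therefore adjust the identifications successively and patch them. After enlarging the neighbourhoods defining $\eta_j$, we obtain $A\cong B_\chi+a$ with $\|a\|_{C^4(Z_j)}\le C\eta_j$.

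Let $E_k$ be the energy on $Z[m+k,n-k]$. Since $A$ is ASD, Stokes' theorem expresses $E_k$ through boundary integrals of $\operatorname{tr}(a\wedge d_{B_\chi}a+\frac23a^3)$. An infinite end contributes zero, since $\eta_j\to0$ there. Hence, for a fixed $R$,
$$E_{k+R}\le E_k\le C(E_{k-R}-E_{k+R}).$$
So $E_{k+R}\le\frac C{C+1}E_{k-R}$, which gives the exponential bound. ∎

The lemma also applies to $S^3\times\mathbb R$, with $G$ trivial.

An *instanton* will mean a finite-energy ASD connection on $Z$. By the lemma, it converges exponentially to a connection $B_\chi$ at each end. Its *charge* is $\kappa=\|F_A\|^2_{L^2}/8\pi^2$. If both limits are $\theta$, then $\kappa$ is a relative Chern number and hence an integer. Passing to the universal cover shows that $p\kappa\in\mathbb Z$ in general.

### 4.2. Linear theory

Let $P$ be a connected oriented Riemannian 4-manifold over $BG$ that consists of a compact part and $m\geq1$ copies of ends of $Z$. When $\chi=1$ we also allow ends $S^3\times[0,\infty)$. Let $L^2_{k,\delta}$ denote the Sobolev space with weight $e^{\delta|\tau|}$ on the ends.

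We use Taubes's criterion [T, §§3–4]. An end-periodic elliptic complex is Fredholm for a given weight if the induced complex on $X$, twisted by each $z\in\mathbb C^*$ on the corresponding circle, is exact. Weight zero corresponds to $|z|=1$.

**Lemma 4.2.** *Use coefficients $\mathbb C_\chi$.*

1. *The Laplacian on 2-forms is Fredholm for all small weights, with the same kernel $\mathcal H$. Harmonic projection is an isomorphism $H^2_c(P)\to\mathcal H$ that preserves the intersection form.*
2. *For small $\delta>0$, the weighted complex $\Omega^0\xrightarrow{d}\Omega^1\xrightarrow{d^+}\Omega^+$ is Fredholm. Its index $h^1-h^0-h^2$ is*
$$i_\chi(P)=\dim H^1_c(P;\mathbb C_\chi)-b^+(P;\mathbb C_\chi).$$

*Proof.* The homology and cohomology of $Z$ with coefficients $\mathbb C_\chi$ vanish in degrees 1 and 2. This has three consequences.

* We have $H^2_c(Z)=H^3_c(Z)=0$.
* The first cohomology at infinity vanishes, since it lies between $H^1(Z)$ and $H^2_c(Z)$ in an exact sequence.
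* By the Wang sequence, $H^2(X;\mathbb C_\chi\otimes\mathbb C_z)=0$ for all $z$. The groups $H^0$ and $H^1$ vanish for $z\neq1$.

The last statement shows that the Laplacian on 2-forms is Fredholm on $P$ for small weights. It is invertible on $Z$ with the periodic metric. By self-adjointness and continuity its index is zero, so the kernels for weights $\delta$ and $-\delta$ have equal dimension. One contains the other, so they coincide.

A compactly supported closed 2-form differs from its harmonic projection by $d\xi$ with $\xi\in L^2_1$. So projection preserves the intersection form. It is injective on $H^2_c(P)$ because the first cohomology at infinity vanishes.

For surjectivity, take $h\in\mathcal H$, cut it off to one end, and regard the result as a form on $Z$. Since $H^3_c(Z)=0$, a compactly supported correction makes it closed. Invertibility of the Laplacian on $Z$ then provides an $L^2_1$ primitive. Cutting off these primitives shows that $h$ is the projection of a compactly supported closed form. This proves part 1.

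The twisted complexes in part 2 are exact for $|z|=1$, $z\ne1$. By analyticity they are exact outside a discrete set of $z$. This gives the Fredholm property for small $\delta>0$.

Clearly $h^0=0$. If $a$ decays and $d^+a=0$, then $da=0$ by Stokes' theorem. Far out on each end, $a$ is exact. By the Poincaré inequality on the slabs $Z[j,j+2]$, it has a primitive there in the weighted space. Hence $h^1=\dim H^1_c(P)$. The cokernel of $d^+$ consists of closed self-dual forms of weight $-\delta$. By part 1, it has dimension $b^+$. ∎

### 4.3. Moduli spaces

Fix a sufficiently small $\delta\in(0,\delta_0)$. For $\kappa>0$, let $M(\chi,\kappa)$ be the set of isomorphism classes of instantons of charge $\kappa$ with limit $\theta$ at $-\infty$ and limit $B_\chi$ at $+\infty$.

We use the usual weighted description [T, §7; D3, Chapter 4]. Choose a reference connection $A_0$ with Chern–Weil integral $\kappa$ that equals these flat connections on the ends. Put
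$$\mathcal A=A_0+L^2_{3,\delta},\qquad \mathcal G=\{g: g-1\in L^2_{4,\delta}\},\qquad \mathcal G^+=\{g:\nabla_{A_0}g\in L^2_{3,\delta}\}.$$
Then $\mathcal G^+/\mathcal G=\mathrm{Stab}(\theta)\times\mathrm{Stab}(B_\chi)$. By Lemma 4.1, $M(\chi,\kappa)$ is the quotient of the space of ASD connections in $\mathcal A$ by $\mathcal G^+$.

These instantons are irreducible, even on the universal cover of $Z$. Otherwise the curvature would give a nonzero $L^2$ harmonic 2-form on that cover. This contradicts Lemma 4.2, since $H^2_c(Z;\mathbb C_\chi)=0$ for all $\chi$.

The Freed–Uhlenbeck argument [FU, Chapter 3; DK, §4.3] now applies. If the linearized equation, including variations of the metric in a ball, is not surjective at $A$, then $A$ is reducible on an open set. By unique continuation, it is then reducible on the universal cover. Therefore, after a generic small perturbation in our second ball, every $M(\chi,\kappa)$ is a manifold of its expected dimension.

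**Lemma 4.3.** *The space $M:=M(1,1)$ is an orientable 5-manifold. For $\chi\ne1$, the expected dimension of $M(\chi,\kappa)$ is*
$$8\kappa-2-\rho_{\chi^2}(X).$$

*Proof.* Write $\operatorname{ind}$ for the real index of the weighted deformation complex, defined using $\mathcal G$. We use excision, together with its standard consequence that changing the relative Chern–Weil integral by $k$ changes the index by $8k$ [DK, §7.1].

Lemma 4.2 gives $\operatorname{ind}(Z,\theta)=3$. Therefore $\dim M=3+8-6=5$. Every element of $\mathcal G$ is homotopic to a compactly supported one. By excision, its action on the orientation of the determinant line can be computed on a closed manifold. There the action is trivial for $SU(2)$ bundles [D2]. Since $\mathcal G^+/\mathcal G$ is connected, $M$ is orientable.

Now let $\chi\ne1$, and put $\psi=\chi^2$. Then $\psi\neq1$ because $p$ is odd, and $\operatorname{ad}B_\chi=\mathbb R\oplus\mathbb C_\psi$. Choose $A_0$ to be trivial on $\tau\le1$. Choose a connected smooth $V$ over $BG$ with $\partial V=mY$. Form $P$ by attaching $m$ copies of $Z[0,\infty)$ to $V$.

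We first show that the Euler characteristic $e$ of $H_*(P;\mathbb C_\psi)$ equals that of $H_*(P;\mathbb C)$. The $\mathbb ZG$-chain complexes of $Y$ and $Z$ are equivalent to finite complexes of finitely generated projective modules. By Mayer–Vietoris, the same holds for the direct sum of the complexes of the two halves of $Z$. It therefore holds for each half, and for $P$. By Swan's theorem [S], finitely generated projective $\mathbb ZG$-modules are rationally free. The claim follows.

By Lemma 4.2, the intersection forms of $P$ are nondegenerate. With coefficients $\mathbb C_\psi$, duality gives
$$b_0=b_4=0,\qquad b_3=\dim H^1_c=b_1.$$
With coefficients $\mathbb C$, it gives
$$b_0=1,\qquad b_4=0,\qquad b_3=\dim H^1_c=b_1+m-1.$$
Consequently
$$2i_\psi(P)=-e-\sigma_\psi(P),\qquad 2i_1(P)=m-e-\sigma(P).$$
Compact pieces of $Z$ have zero intersection forms. By Novikov additivity, $P$ and $V$ therefore have the same signatures. Thus
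$$2i_\psi(P)-2i_1(P)=-m\big(1+\rho_\psi(X)\big).$$

Let $A_P$ be the connection that is trivial on $V$ and equals $A_0$ on each end. It agrees with the flat connection $B_\chi$ near infinity, and its Chern–Weil integral is $m\kappa$. Excision gives
$$
\begin{aligned}
m\big(\operatorname{ind}(Z,A_0)-3\big)&=\operatorname{ind}(P,A_P)-\operatorname{ind}(P,\theta)\\
&=8m\kappa+\operatorname{ind}(P,B_\chi)-\operatorname{ind}(P,\theta)\\
&=8m\kappa+2i_\psi(P)-2i_1(P).
\end{aligned}
$$
So $\operatorname{ind}(Z,A_0)=8\kappa+2-\rho_\psi(X)$. Subtracting $\dim\mathcal G^+/\mathcal G=4$ gives the result. ∎

## 5. Concentrated instantons

Donaldson's centre and scale are defined using the smallest smoothed ball that contains half the energy [D1; FU, Chapter 8]. This construction is local, and $Z$ has bounded geometry. For small $\lambda_0$ it gives a smooth map
$$(c,\lambda):M_0=\{A\in M:\lambda(A)<\lambda_0\}\longrightarrow Z\times(0,\lambda_0)$$
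with the following properties.

* If a sequence in $M$ bubbles at $x$, the bubble takes all the energy, and $(c,\lambda)\to(x,0)$.
* As $\lambda\to0$, the connection rescaled by $1/\lambda$ about $c$ converges on compact sets to the standard instanton $I_0$. In particular, the energy outside $B(c,K\lambda)$ is arbitrarily small when $K$ is large and $\lambda$ is small.
* In Euclidean coordinates, the centre and the logarithm of the scale define a smooth gauge-invariant function $f$, with values in $\mathbb R^5$, of connections near $I_0$ on a fixed large ball. The nearby standard instantons $I_v$ are parametrized by $f(I_v)=v$.

We need the following form of the collar theorem of Donaldson and Taubes. We include a proof because $Z$ does not satisfy the fundamental group hypothesis of [T].

**Proposition 5.1.** *For small $\lambda_0$, the map $(c,\lambda)$ is proper and has degree $\pm1$.*

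*Proof.* Take $\lambda_0$ small enough that the energy outside $B(c,1)$ is less than $\epsilon_0^2$. If $(c,\lambda)$ stays in a compact set, there is no bubbling, and Lemma 4.1 gives uniform decay on both ends. Since $\delta<\delta_0$, a subsequence converges in $M$. So the map is proper.

It now suffices to show that, for large $T$, the point $(x_0,e^{-T})$ has exactly one preimage and that this preimage is a regular point.

*Norms.* Change the metric conformally so that the annulus $e^{-T}\le|x|\le1$ about $x_0$ becomes a neck $S^3\times[0,T]$, and the inner ball becomes a cap of fixed size. This exhibits $Z$ as the result of gluing $Z\setminus\{x_0\}$ and $\mathbb R^4$ along cylindrical ends.

Let $\|\cdot\|_k$ be the sum of the $L^2_{k,\delta}$ norm on $Z\setminus B(x_0,1)$, the $L^2_k$ norm on the cap, and the $L^2_k$ norms on all the unit segments of the neck. Then $\|a\wedge b\|_3\le C\|a\|_3\|b\|_3$. All constants in this proof are independent of $T$.

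Choose gauges for $I_v$, smooth in $v$, that decay exponentially on the cylindrical end. Cut $I_v$ off in the middle of the neck and extend it by $\theta$. This gives connections $A_T^v$ with $\|F^+(A^v_T)\|_2\to0$ as $T\to\infty$, uniformly for small $v$.

*Right inverses.* On $Z\setminus\{x_0\}$, the operator $d^+(d^+)^*$ is invertible by Lemma 4.2. On $\mathbb R^4$ with its cylindrical end, the corresponding operator for $I_0$ is Fredholm. It is invertible because $I_0$ is unobstructed.

Both operators remain uniformly invertible after conjugation by small exponential weights. Hence the norms of their inverses between unit-size pieces decay exponentially with the distance between the pieces. This gives right inverses of $d^+$ and $d_{I_0}^+$ that are bounded in the norms above.

Patch these right inverses using cutoffs of slope $O(1/T)$. The result is an approximate right inverse of $d_A^+$, with error $O(1/T+\|A-A^0_T\|_3)$. So for large $T$, and for $A$ in a fixed small ball about $A_T^0$, there is a uniformly bounded right inverse $Q_A$. It depends continuously on $A$.

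*Existence.* For $A=A^v_T$, the contraction principle solves
$$\xi+(Q_A\xi\wedge Q_A\xi)^+=-F^+(A).$$
This gives a continuous family of elements of $M$ at distance $o(1)$ from $A_T^v$. On this family $f=v+o(1)$. By Brouwer's theorem, some member has $f=0$.

*Regularity.* Every instanton $A\in M$ with $(c,\lambda)=(x_0,e^{-T})$ has a gauge in which $\|A-A_T^0\|_3=o(1)$. Indeed, as $T\to\infty$ it converges to $I_0$ on compact subsets of $\mathbb R^4$. On compact subsets of $Z\setminus\{x_0\}$ it converges to a flat connection, which is trivial because the limit at $-\infty$ is trivial. Lemma 4.1 gives small, exponentially decaying bounds on the neck and on the two ends. These pieces are arranged in a tree with connected overlaps, so the gauges can be matched successively, starting from the cap.

Cut off the five derivatives $\partial I_v/\partial v$ at $v=0$, and apply $1-Q_Ad_A^+$. The resulting uniformly bounded vectors span a subspace $H\subset\ker d_A^+$. In this basis, $df|_H$ is within $o(1)$ of the identity. Since $df$ vanishes on gauge directions and $\dim M=5$, we obtain
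$$\ker d_A^+=H\oplus d_A(\operatorname{Lie}\mathcal G^+).$$
In particular, $A$ is a regular point of $(c,\lambda)$.

*Uniqueness.* Suppose that $A$ and $A+a$ are two such instantons, in gauges with $\|a\|_3$ small. Then $a+Q_A(a\wedge a)^+$ lies in $\ker d_A^+$. Write it as $h+d_Au$ with $h\in H$. From $f(A+a)=f(A)$ we get $\|h\|_3\le C\|a\|_3^2$, and hence
$$\|a-d_Au\|_3\le C\|a\|_3^2 .$$
Irreducibility of $I_0$ bounds $u$ on the cap by $C\|d_Au\|_3$. Integrating $|d|u||\le|d_Au|$ extends this bound to all of $Z$. The constant is independent of $T$ because our norm sums over the segments of the neck. The same bound follows for the $L^2_4$ norm of $u$ on each unit-size piece.

Therefore the gauge transformation $\exp u$ takes $A+a$ to $A+a'$ with $\|a'\|_3\le C\|a\|^2_3$. Iterating this step produces a convergent sequence of gauge transformations. So $A+a$ is gauge equivalent to $A$. ∎

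## 6. Proof of Theorem C

The second inequality follows from the first by interchanging the ends of $Z$. Suppose that the first inequality fails, so that
$$\rho_\chi(X)>6-8/p\quad\text{for all }\chi\ne1 .$$
Recall that $p\kappa\in\mathbb Z$. By Lemma 4.3, the expected dimension of $M(\chi,\kappa)$ is then negative whenever $\chi\neq1$ and $\kappa<1$. For $\chi=1$ the charge is an integer. Hence
$$M(\chi,\kappa)=\varnothing\quad\text{for all }\chi\text{ and all }0<\kappa<1.\tag{3}$$

### Step 1. A compact 4-manifold

Choose a smooth function $\phi:Z\to[0,1]$ equal to $1$ on $\tau\le0$ and to $0$ on $\tau\ge1$. Define
$$\Phi:M\to\mathbb R,\qquad \Phi(A)=\frac1{8\pi^2}\int_Z\phi\,|F_A|^2 .$$
Fix a regular value $\epsilon\in(0,\frac14)$ with $8\pi^2\epsilon<\epsilon_0^2$.

We claim that every sequence in $\Phi^{-1}(\epsilon)$ has a subsequence that either converges in $M$ or satisfies $\lambda\to0$. If there is bubbling, then $\lambda\to0$. Otherwise a subsequence converges locally to an instanton $A_\infty$ of charge at most one.

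Along the sequence, the energy on $\tau\le0$ is less than $\epsilon_0^2$. So Lemma 4.1 gives uniform decay to $\theta$ at $-\infty$. It follows that $A_\infty$ has limit $\theta$ there and that $\Phi(A_\infty)=\epsilon$. In particular, its charge is positive. By (3), its charge is one. No energy is lost, so Lemma 4.1 also applies uniformly near $+\infty$. The subsequence therefore converges in $M$, proving the claim.

Choose a small $\lambda_1$ that is a regular value of $\lambda$ on both $M_0$ and $M_0\cap\Phi^{-1}(\epsilon)$. By the claim,
$$N=\Phi^{-1}(\epsilon)\setminus\{\lambda<\lambda_1\}$$
is a compact oriented 4-manifold. Its boundary is $\Phi^{-1}(\epsilon)\cap S$, where $S=\lambda^{-1}(\lambda_1)$.

### Step 2. The boundary represents a generator of $H_3(Z)$

By Proposition 5.1, the map $c:S\to Z$ is proper and has degree $\pm1$. If $\lambda_1$ is small, then $|\Phi-\phi\circ c|<\epsilon/4$ on $S$.

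Choose a smooth function $b$ equal to $0$ on $[0,\epsilon/2]$ and to $1$ on $[2\epsilon,1]$. Both $d(b\circ\Phi)$ and $b\circ\Phi-b\circ\phi\circ c$ have compact support on $S$. For any closed 3-form $\omega$ on $Z$, Stokes' theorem gives
$$\int_{\partial N}c^*\omega=\pm\int_Sd(b\circ\Phi)\wedge c^*\omega=\pm\int_Zd(b\circ\phi)\wedge\omega=\pm\int_Y\omega .$$
Since $H_3(Z;\mathbb Z)\cong\mathbb Z$, we conclude that
$$c_*[\partial N]=\pm[Y].\tag{4}$$
The class $[Y]$ is a generator, because it has intersection number $\pm1$ with a proper line joining the ends.

### Step 3. The map $c_*:H_1(\partial N)\to H_1(Z)$ extends to $H_1(N)$

Let $E\to Z$ be the charge-one bundle, trivialized on the ends. Given $g\in\mathcal G$, deform it to have compact support. Use it as a clutching map to form a bundle $E_g\to S^1\times Z$. The first basis vector $e_1$ gives a section of $E_g$ near infinity, and hence a relative Euler class in
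$$H^4_c(S^1\times Z)\cong H_1(S^1\times Z).$$
Project this class to $H_1(Z)$. Concatenating zero sets of sections shows that the result is additive in $g$. We obtain a homomorphism
$$\mu:\pi_1(\mathcal A/\mathcal G)=\pi_0\mathcal G\longrightarrow H_1(Z)=G .$$

The ASD connections modulo $\mathcal G$ form a principal bundle over $M$ with group $(SU(2)\times SU(2))/\pm1$. This group is connected and has fundamental group $\mathbb Z/2$. Since $p$ is odd, $\mu$ descends to a homomorphism $H_1(M)\to G$.

We show that $\mu=\pm c_*$ on $H_1(\partial N)$ when $\lambda_1$ is small. Fix a small radius $r$, and then a small $\eta>0$. The centres of points of $\partial N$ lie in $Z_0$. As $\lambda_1\to0$, these connections converge to $\theta$ away from their centres, with uniform decay on the ends. So for each of them, and for any framing at $-\infty$, there is a section $s$ of $E$ over $Z\setminus B(c(A),r/2)$ satisfying
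$$s\to e_1\ \text{at }-\infty,\qquad \sup e^{\delta|\tau|}|\nabla_As|<\eta .$$
These conditions are convex in $s$, open in $A$, and invariant under $\mathcal G$. For small $\eta$, they force $|s|>\frac12$.

Lift a loop in $\partial N$ to $\mathcal A/\mathcal G$. Using a partition of unity in the loop parameter, we obtain a nowhere-zero section of $E_g$ outside the tube of radius $r$ about the graph of $c$. Its limit at $+\infty$ is a loop in $\mathbb C^2\setminus\{0\}$, which can be contracted to $e_1$.

The Euler class is therefore dual to a multiple of the graph of $c$. Restricting to one copy of $Z$ shows that this multiple is the charge, namely one, up to a universal sign. Thus $\mu=\pm c_*$ on $H_1(\partial N)$.

### Step 4. The contradiction

Let $x\in H^1(Z;\mathbb Z/p)$ be a generator, and let $\beta$ be the Bockstein. Since $Z\simeq L(p,q)$, the class $x\smile\beta x$ generates $H^3(Z;\mathbb Z/p)$. By (4),
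$$\langle c^*x\smile\beta c^*x,\ [\partial N]\rangle\ne0 .$$
By Step 3, $c^*x$ extends over the compact oriented manifold $N$, so this number is zero. This contradiction proves Theorem C, and with it Theorems A and B. ∎

## References

[APS] M. Atiyah, V. Patodi, I. Singer, *Spectral asymmetry and Riemannian geometry II*, Math. Proc. Cambridge Philos. Soc. 78 (1975).

[B] A. Bak, *Odd dimension surgery groups of odd torsion groups vanish*, Topology 14 (1975).

[CaG] A. Casson, C. Gordon, *On slice knots in dimension three*, Proc. Sympos. Pure Math. 32 (1978).

[CG] A. Conway, D. Galvin, *Non-smoothable surfaces in the 4-sphere*, arXiv:2603.22202.

[D1] S. Donaldson, *An application of gauge theory to four-dimensional topology*, J. Differential Geom. 18 (1983).

[D2] S. Donaldson, *The orientation of Yang–Mills moduli spaces and 4-manifold topology*, J. Differential Geom. 26 (1987).

[D3] S. Donaldson, *Floer Homology Groups in Yang–Mills Theory*, Cambridge, 2002.

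[DK] S. Donaldson, P. Kronheimer, *The Geometry of Four-Manifolds*, Oxford, 1990.

[FH] F. T. Farrell, W.-C. Hsiang, *A formula for $K_1R_\alpha[T]$*, Proc. Sympos. Pure Math. 17 (1970).

[FQ] M. Freedman, F. Quinn, *Topology of 4-Manifolds*, Princeton, 1990.

[FS] R. Fintushel, R. Stern, *Pseudofree orbifolds*, Ann. of Math. 122 (1985).

[FU] D. Freed, K. Uhlenbeck, *Instantons and Four-Manifolds*, Springer, 1984.

[Fu] M. Furuta, *Homology cobordism group of homology 3-spheres*, Invent. Math. 100 (1990).

[H] J. Hillman, *Four-Manifolds, Geometries and Knots*, Geom. Topol. Monogr. 5 (2002).

[K3] R. İ. Baykur, R. Kirby, D. Ruberman (eds.), *K3: A New Problem List in Low-Dimensional Topology*, Math. Surveys Monogr. 295, AMS, 2026.

[KPR] D. Kasprowski, M. Powell, A. Ray, *Counterexamples in 4-manifold topology*, arXiv:2203.13332.

[KR] H. J. Kim, D. Ruberman, *Topological triviality of smoothly knotted surfaces in 4-manifolds*, Trans. Amer. Math. Soc. 360 (2008).

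[KS] S. Kwasik, R. Schultz, *Toral and exponential stabilization for homotopy spherical spaceforms*, Math. Proc. Cambridge Philos. Soc. 137 (2004).

[O] P. Olum, *Mappings of manifolds and the notion of degree*, Ann. of Math. 58 (1953).

[R] A. Ranicki, *Algebraic L-theory III: twisted Laurent extensions*, Lecture Notes in Math. 343 (1973).

[S] R. Swan, *Induced representations and projective modules*, Ann. of Math. 71 (1960).

[T] C. Taubes, *Gauge theory on asymptotically periodic 4-manifolds*, J. Differential Geom. 25 (1987).

[Tan] M. Taniguchi, *Seifert hypersurfaces of 2-knots and Chern–Simons functional*, arXiv:1910.02234.

[W] C. T. C. Wall, *Surgery on Compact Manifolds*, Academic Press, 1970.

[Z] E. C. Zeeman, *Twisting spun knots*, Trans. Amer. Math. Soc. 115 (1965).
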